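# THE ASYMMETRIC EXCLUSION PROCESS ON A TORUS OF DIMENSION $d\ge 3$ HAS A CUTOFF FOR ALMOST EVERY DRIFT

Claude

*Autonomous unpublished manuscript*

Wilson's technique bounds a mixing time from below by means of one slowly decaying eigenvector. Jonasson [*Ann. Appl. Probab.* **16** (2006) 231–243] showed, in his study of the overhand shuffle, that an approximate eigenvector will do. We develop this idea into a method that also gives upper bounds and needs neither reversibility nor an explicit eigenvector. We apply it to exclusion processes on $\mathbb Z_L^d$, $d\ge3$, with arbitrary finite range jumps and fixed density. Let $\gamma_*/L^2$ be the decay rate of the slowest density wave, given by the Green–Kubo formula. If the coordinates of the drift are rationally independent, there is a cutoff at $\frac{d-2}{2\gamma_*}L^2\log L$. If the drift is orthogonal to a slowest wave, in particular if it is zero, there is a cutoff at $\frac{d}{2\gamma_*}L^2\log L$. In the remaining cases we determine the mixing time within a factor $1+2/d$.

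**1. Introduction.** When a Markov chain moves its cards or particles only a short distance at a time, the last trace of the starting state is usually one long wave. Wilson [18] made a lower bound out of this. If there are $N$ cards and the amplitude of the wave is an eigenvector with relaxation time $t_{\rm rel}$, then the wave typically stays visible until time $\frac12t_{\rm rel}\log N$. Jonasson [8] noticed that the eigenvector need only be approximate. In this way he found the order of the mixing time of the overhand shuffle and gave a new proof of Wilson's bound [17] for the Rudvalis shuffle, and he suggested that the idea should have further uses. Two questions arise. When is the bound sharp, and what can be done if no eigenvector is in sight?

Cutoff is now known for adjacent transpositions (Lacoin [11]), for the overhand and Rudvalis shuffles (Jiang [6, 7]), and for symmetric exclusion on tori of any dimension (Hermon, Kozma and Salez [4]). In these examples a single card moves as a Markov chain in its own right, and this is where the eigenvector comes from. The basic model without this property is the *asymmetric exclusion process*, which may be viewed as a biased shuffle of red and black cards. On a segment it is reversible and has a cutoff (Labbé and Lacoin [10]). On a cycle the totally asymmetric process mixes in time of order $L^{3/2}$, without cutoff (Schmid and Sly [15]). On tori of higher dimension, the logarithmic Sobolev inequality [19] gives an upper bound of order $L^2\log L$, but we know of no sharp result for nonsymmetric rates.

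Here we treat $d\geq 3$. Let $v$ be the drift of a free particle and $D$ the bulk diffusion matrix. For $k\in\mathbb Z^d\setminus\{0\}$ put $\gamma_k=4\pi^2\,k\cdot Dk$, and let
$$\gamma_*=\min_k\gamma_k,\qquad \gamma_\perp=\min\{\gamma_k:k\cdot v=0\},$$
with $\min\emptyset=\infty$. We prove that, for every $\alpha\in(0,1)$,
$$\max\Big\{\frac{d-2}{2\gamma_*},\frac d{2\gamma_\perp}\Big\}-o(1)\le\frac{t_{\rm mix}(\alpha)}{L^2\log L}\le\frac{d-2}{2\gamma_*}+\frac1{\gamma_\perp}+o(1).\tag{1.1}$$
The two sides agree if $\gamma_\perp=\gamma_*$, and then Wilson's prediction is correct. They also agree if $\gamma_\perp=\infty$, which is the case for almost every choice of rates. There is then a cutoff, but at only $(d-2)/d$ times the predicted time.

The reason is that a wave of height $\epsilon$ with $k\cdot v\ne0$ steepens and breaks in time $L/\epsilon$. This is faster than diffusion until $\epsilon$ is of order $1/L$. The slow exponential decay therefore runs from $L^{-1}$, rather than from $1$, down to the noise level $L^{-d/2}$.

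In Section 2 we describe the model and collect some standard tools. Section 3 shows that the likelihood of the current state is governed by finitely many waves; the first step is a two-scale argument in the spirit of [3]. In Section 4 we construct approximate eigenvectors. The correctors and the matrix $D$ go back to Esposito, Marra and Yau [2], who also identified the critical height $1/L$, and to Landim and Yau [12]. We include a short construction along the lines of [16], and we use the flow argument of Jara and Menezes [5]. Section 5 shows that high waves break. It borrows the level set description of conservation laws from [13]; for the deterministic equation the role of the condition $k\cdot v\ne0$ is known [14]. In Section 6 we combine these results into a two-sided version of Wilson's lemma and prove (1.1).

## 2. Preliminaries.

2.1. *Basic definitions.* For a chain with stationary distribution $\pi$, let $t_{\rm mix}(\alpha)$ be the first time at which the total variation distance to $\pi$ is at most $\alpha$ from every starting state. There is a *cutoff* at $T_L$ if $t_{\rm mix}(\alpha)/T_L\to1$ for every $\alpha\in(0,1)$. A *density* is a function $f\ge0$ with $\pi[f]=1$, and $\operatorname{Ent}f=\pi[f\log f]$. Limits are taken as $L\to\infty$, and $L$ is always assumed large. Constants $c,C>0$ do not depend on $L$.

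2.2. *The exclusion process.* Fix $d\ge3$, $\rho\in(0,1)$ and a finitely supported function $p:\mathbb Z^d\setminus\{0\}\to[0,\infty)$ whose support generates the group $\mathbb Z^d$. Put $N=L^d$ and place $\lfloor\rho N\rfloor$ particles on distinct sites of $\mathbb Z_L^d$. A particle at $x$ jumps to $x+z$ at rate $p(z)$, provided that this site is empty. Write
$$s(z)=\frac{p(z)+p(-z)}2,\qquad a(z)=\frac{p(z)-p(-z)}2,\qquad v=\sum_z z\,a(z).$$
Let $\eta_x\in\{0,1\}$ be the occupation of $x$. A superscript $xy$ on a configuration or a set means that $x$ and $y$ are exchanged, and $\nabla_{xy}g(\eta)=g(\eta^{xy})-g(\eta)$. The generator is $\mathcal L=\mathcal S+\mathcal A$, with symmetric and antisymmetric parts
$$\mathcal S=\tfrac12\sum_{x,y}s(y-x)\nabla_{xy},\qquad \mathcal A=\tfrac12\sum_{x,y}a(y-x)(\eta_x-\eta_y)\nabla_{xy}.$$
The stationary distribution $\pi$ is uniform. If $\mu$ is the product measure of density $\rho$, then $\pi\le C\sqrt N\mu$.

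*We let $X_t$ be the configuration at time $L^2t$*, and write $\mathbb P_\pi$ for the law of the stationary chain. Put
$$I(f)=L^2\pi[\sqrt f(-\mathcal S)\sqrt f],\qquad \ell=\lceil\log^dN\rceil,\qquad\kappa(h)=\sqrt{h/L^{d-2}}.$$
The functional $I$ is convex. By writing transpositions as bounded products of other transpositions, one sees that $I(f)$ is comparable to $L^2\sum_b\pi[(\nabla_b\sqrt f)^2]$, where $b$ runs over nearest neighbor edges.

Put $\chi=\rho(1-\rho)$, $\omega_x=(\eta_x-\rho)/\sqrt\chi$ and $\omega_A=\prod_{x\in A}\omega_x$. A *local function* is a finite sum $g=\sum_A\hat g(A)\omega_A$ over sets $A\subset\mathbb Z^d$, and $|A|$ is the *degree* of a term. We call $g$ *nonlinear* if all its terms have degree at least 2, and *balanced* if $\sum_{|A|=n}\hat g(A)=0$ for every $n$. Using $\omega_x^2=1+(1-2\rho)\omega_x/\sqrt\chi$, one finds
$$\mathcal A\omega_A=\sum_{x\in A,\,y\notin A}a(y-x)\big[2\sqrt\chi\,\omega_{A\cup y}-(1-2\rho)\omega_{A^{xy}}-2\sqrt\chi\,\omega_{A\setminus x}\big].\tag{2.1}$$
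We write the three terms as $\mathcal A_+$, $\mathcal A_0$ and $\mathcal A_-$. Then $\mathcal A_-=-\mathcal A_+^*$. The operator $\mathcal S$ preserves degrees.

2.3. *Wilson's technique.* Let $\tau_x$ denote translation by $x$. The *waves* are
$$Y_k(g)=N^{-1/2}\sum_xe^{2\pi ik\cdot x/L}\tau_xg,\qquad Y_k=Y_k(\omega_0),\qquad U_n=\sum_{0<|k|\le n}|Y_k|^2,$$
where $|k|$ is the maximum norm. Note that $Y_k(\tau_zg)=e^{-2\pi ik\cdot z/L}Y_k(g)$. Apply (2.1) to $A=\{0\}$ and pair the terms $z$ and $-z$. For fixed $k\neq0$ this gives
$$L^2\mathcal LY_k=(i\nu_k-\sigma_k+o(1))Y_k-iLY_k(w_k)+\sum_{z:a(z)\neq0}O(1)Y_k(\omega_0\omega_z),\tag{2.2}$$
where the $o(1)$ and $O(1)$ are scalars and
$$\nu_k=2\pi(1-2\rho)L\,k\cdot v,\quad \sigma_k=2\pi^2\sum_zs(z)(k\cdot z)^2,\quad w_k=2\pi\sqrt\chi\sum_z(k\cdot z)a(z)\omega_0\omega_z.$$

If $a=0$, then $Y_k$ is an eigenvector and Wilson's lemma applies. The extension in [8] allows an error that is uniformly small. Here the error $LY_k(w_k)$ is typically $L$ times larger than $Y_k$, and it changes the decay rate. We will therefore correct $Y_k$, and measure the remaining error by its mean under densities $f$ with a given value of $I(f)$.

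2.4. *Some standard inequalities.* We use Yau's logarithmic Sobolev inequality [19]. If $\pi'$ is uniform on the configurations with any given number of particles in a cube $B$ of side $R$, then
$$\operatorname{Ent}_{\pi'}f\le CR^2\sum_{b\subset B}\pi'[(\nabla_b\sqrt f)^2]\tag{2.3}$$
for every density $f$. In particular $\operatorname{Ent}f\le C_0I(f)$ on the torus. Hence the entropy of the law of $X_t$ decays at rate at least $2/C_0$; see [1].

Let $g$ be real and local with $\mu[g]=0$, and put $W=(\tau_xg)_x$. The bounded differences inequality gives $\mu[e^{t\cdot W}]\le e^{C|t|_2^2}$ for real vectors $t$. Let $M$ be a positive semidefinite matrix of norm at most $b$. Taking $t$ to be a Gaussian vector with covariance a small multiple of $M/b$, we get
$$\pi[\exp(c\,W^*MW/b)]\le C\sqrt N\exp(\operatorname{tr}M/b).\tag{2.4}$$
By the entropy inequality, every density $f$ then satisfies
$$\pi[f\,W^*MW]\le C\big(\operatorname{tr}M+b(\operatorname{Ent}f+\log N)\big).\tag{2.5}$$
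The constants depend on $g$ but not on $M$. For $\sum_km_k|Y_k(g)|^2$ with $m_k\geq0$, the trace is $\sum m_k$ and the norm is $\max m_k$.

Next, recall the Donsker–Varadhan formula and the Feynman–Kac bound; see [9], Appendix 1:
$$I(f)=\sup_{\phi>0}\pi\Big[f\,\frac{-L^2\mathcal S\phi}{\phi}\Big],\qquad \log\mathbb E_\pi e^{\int_0^1V_t(X_t)dt}\le\int_0^1\sup_f\big(\pi[fV_t]-I(f)\big)dt.\tag{2.6}$$
Let $E$ be an event with $\mathbb P_\pi(E)\ge e^{-2h}$, and let $f_t$ be the density of $X_t$ given $E$. Then
$$f_t\le e^{2h},\qquad\int_0^1I(f_t)\,dt\le2h.\tag{2.7}$$
Indeed, for $V_t=-L^2\mathcal S\phi_t/\phi_t$ the last supremum in (2.6) is at most 0. Jensen's inequality then gives $\int_0^1\pi[f_tV_t]dt\le2h$, and it remains to optimize over $\phi_t$.

Finally, the total jump rate of $X_t$ is at most $CL^2N$. Suppose that a real function of $(t,X_t)$ changes by at most $b$ at each jump. Then, from any starting state, its Dynkin martingale satisfies
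$$\mathbb E\,e^{uM_t}\le\exp(Cu^2b^2L^2N)\qquad(t\le1,\ |u|b\le1).\tag{2.8}$$

**3. The likelihood is governed by a few waves.** We first show that entropy which is not carried by long waves is dissipated quickly.

LEMMA 3.1 (The few waves lemma). *For every $\delta>0$ there are $n$ and $K$ such that every density satisfies*
$$\operatorname{Ent}f\le\delta I(f)+K\pi[fU_n]+K\log N.\tag{3.1}$$

PROOF. Cover the torus by at most $J^d$ cubes $B$ of side $\lceil L/J\rceil$, with each site in at most $2^d$ of them. The quantity $\operatorname{Ent}f$ is at most the entropy of $f\pi$ relative to $\mu$. Since $\mu$ is a product measure, this is at most the sum over $B$ of the mean relative entropies in $B$ given the configuration outside $B$.

The outside determines the number $m_B$ of particles in $B$. The term for $B$ is therefore the entropy relative to the uniform law with $m_B$ particles, plus minus the logarithm of the binomial probability of $m_B$. The latter is at most $\log(N+1)+(\psi_B\cdot\omega)^2$, where $\psi_B=1_B/\sqrt{|B|}$. By (2.3),
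$$\operatorname{Ent}f\le CJ^{-2}I(f)+CJ^d\log N+\sum_B\pi[f(\psi_B\cdot\omega)^2].$$
Choose $J$ with $CJ^{-2}\le\delta/2$. The part of $\psi_B$ with frequencies $|k|\le n$ contributes at most $2\pi[fU_n]+1$. The remaining part has squared norm at most $CJ/n$, so by (2.5) it contributes at most $C(J/n)(\operatorname{Ent}f+\log N)$. For large $n$ the entropy can be absorbed in the left-hand side. □

The next lemma turns this into a statement about paths. The proof is the usual hypercontractivity computation (see [1]) with a potential added.

LEMMA 3.2 (The likelihood lemma). *Assume (3.1), where $K=0$ is allowed, and put $\beta=2/(1+e^{2/\delta})<1$. Let $f_t$ be the density of $X_t$, for an arbitrary initial law. For $h,M,y\ge0$, the probability that*
$$\log f_0(X_0)\le h,\qquad\int_0^1U_n(X_t)dt\le M,\qquad\log f_1(X_1)>\beta h+2KM/\delta+y$$
*is at most $N^Ke^{-y/2}$.*

PROOF. Let $\phi_0=f_01_{\{f_0\le e^h\}}$, and let $\phi_t$ solve $\partial_t\phi=L^2\mathcal L^*\phi-(K/\delta)U_n\phi$. Put $q=q(t)=1+e^{2(t-1)/\delta}$ and $f=\phi^q/\pi[\phi^q]$. Then
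$$\frac d{dt}\log\|\phi\|_q=\frac{q'}{q^2}\operatorname{Ent}f+\frac{L^2\pi[\phi^{q-1}\mathcal L^*\phi]}{\pi[\phi^q]}-\frac K\delta\pi[fU_n].$$
For $0\le\sigma\le\frac12$, the inequality of arithmetic and geometric means gives
$$\sigma x+(1-\sigma)x'-x^\sigma x'^{\,1-\sigma}\ge\sigma(\sqrt x-\sqrt{x'})^2.$$
Apply this with $\sigma=1-1/q$ to the values of $\phi^q$ before and after a jump. Since $\pi$ is stationary, it shows that the middle term above is at most $-2(1-1/q)I(f)$.

Now $\delta q'/q^2\le\min\{1,2(1-1/q)\}$. By (3.1) the derivative is at most $(q'/q^2)K\log N$, and so
$$\|\phi_1\|_2\le N^K\|\phi_0\|_{q(0)}\le N^Ke^{\beta h/2}.$$
Put $y'=\beta h+2KM/\delta+y$. By the Feynman–Kac formula, the probability in question is at most
$$e^{KM/\delta}\pi[\phi_11_{\{f_1>e^{y'}\}}]\le e^{KM/\delta}\|\phi_1\|_2\,e^{-y'/2},$$
where we used $\pi(f_1>e^{y'})\le e^{-y'}$. □

**4. Approximate eigenvectors.** Fix $k\ne0$. Call $(f,h)$ *admissible* if $f$ is a density, $I(f)\le h$ and $h\ge\ell$. In that case $\operatorname{Ent}f+\log N\le Ch$. Let $\omega^R$ be the average of $\omega_y$ over $y\in\{0,\dots,R-1\}^d$.

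LEMMA 4.1 (The flow lemma). *Let $A$ be a fixed nonempty finite set, disjoint from $\{0,1,\dots\}^d$. For admissible $(f,h)$ and $1\le R\le R'\le L/2$,*
$$\big|\pi[fY_k(\omega_A(\omega^R-\omega^{R'}))]\big|\le C\Big(R^{1-d/2}\frac{\sqrt h}L+\frac{R'}L\frac h{\sqrt N}\Big),\tag{4.1}$$
$$\big|\pi[fY_k(\omega_A\omega^R)]\big|\le C\Big(R^{1-d/2}\frac{\sqrt h}L+\frac h{\sqrt N}\Big).\tag{4.2}$$

PROOF. If $R'\le2R$, the uniform distribution on the smaller cube can be spread over the larger one, a coordinate at a time, by a flow bounded by $CR^{1-d}$. Adding such flows over dyadic scales gives in general
$$\omega^R-\omega^{R'}=\sum_{i,y}\varphi_i(y)(\omega_y-\omega_{y+e_i}),\qquad\|\varphi\|_2\le CR^{1-d/2},\quad\|\varphi\|_1\le CR',$$
where only edges of the larger cube are used. Thus the function in (4.1) equals
$$N^{-1/2}\sum_{i,y}(\omega_y-\omega_{y+e_i})G_{i,y},\qquad G_{i,y}=\sum_x\varphi_i(y-x)e^{2\pi ik\cdot x/L}\omega_{A+x}.$$
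The function $G_{i,y}$ does not depend on the sites $y$ and $y+e_i$. Exchanging these sites therefore replaces $f$ by $-\frac12\nabla_{y,y+e_i}f$ in the expectation. By the Cauchy–Schwarz inequality, the left-hand side of (4.1) is at most
$$CN^{-1/2}\frac{\sqrt h}{L}\,\pi\Big[f\sum_{i,y}|G_{i,y}|^2\Big]^{1/2}.$$
The sum is a quadratic form in $(\omega_{A+x})_x$ with trace $N\|\varphi\|_2^2$ and norm at most $\|\varphi\|_1^2$. Now (2.5) gives (4.1).

In Fourier variables,
$$\sqrt N\,Y_k(\omega_A\omega^{R'})=\sum_{k'\in\mathbb Z_L^d}\alpha_{R'}(k')Y_{k'}Y_{k-k'}(\omega_A),\qquad|\alpha_{R'}(k')|\le\prod_i\min\Big\{1,\frac L{R'|k'_i|}\Big\},\tag{4.3}$$
where $\alpha_{R'}$ is the Fourier transform of the uniform law on the cube. For $R'=\lfloor L/2\rfloor$ we have $\sum|\alpha_{R'}|\le C\ell$. Bounding each product by the sum of the two squared moduli, we see from (2.5) that the modulus of (4.3) has mean at most $Ch$ under $f\pi$. Together with (4.1) this proves (4.2). □

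Any set with at least two points can be translated so that its lexicographically largest point is 0. So (4.2) with $R=1$ shows that, for every nonlinear $g$,
$$\pi[fY_k(g)]=o(\sqrt h)\quad\text{uniformly over admissible $(f,h)$ with }h\le N/\log N.\tag{4.4}$$

We now construct the corrector. Consider translation invariant functions $F$ on the finite subsets of $\mathbb Z^d$ with at least two points. Write $[A]$ for a translation class, and put
$$\langle F,G\rangle=\sum_{[A]}F(A)G(A),\qquad\|F\|_1^2=\tfrac14\sum_{[A]}\sum_{x,y}s(y-x)|F(A^{xy})-F(A)|^2.$$
As before, the energy $\|F\|_1^2$ is comparable to its nearest neighbor version.

A nonlinear local function $g$ defines such a function, supported on finitely many classes, by $A\mapsto\sum_x\hat g(A+x)$. We use the same letter for it. The operator $\mathcal L$ acts on these functions once the terms of degree one are discarded, and $\langle g,-\mathcal Lg\rangle=\|g\|_1^2$. Let $\mathcal H_1$ be the completion of the finitely supported functions, and let $\mathcal H_{-1}$ be its dual, with norm $\|\cdot\|_{-1}$.

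LEMMA 4.2 (The corrector lemma). *There are nonlinear local functions $g$ for which $\|w_k+\mathcal Lg\|_{-1}$ is arbitrarily small. As this norm tends to 0, $g$ converges in $\mathcal H_1$ to a limit $g_k$ which is linear in $k$, and $\langle w_k,g\rangle\to\|g_k\|_1^2$.*

PROOF. Let $F$ be finitely supported and of degree $n$. For $z\ne0$ put $\phi(z)^2=\sum_{A\ni0,z}F(A)^2$, with $\phi\ge0$. For $z,z'\neq0$, the map $A\mapsto A^{zz'}$ is a bijection between the sets containing $0,z$ and those containing $0,z'$. Hence
$$(\phi(z)-\phi(z'))^2\le\sum_{A\ni0,z}(F(A^{zz'})-F(A))^2.$$
Each class has $n$ members containing 0, so $\phi$ has nearest neighbor energy at most $Cn\|F\|_1^2$. Since $\mathbb Z^d\setminus\{0\}$ is transient,
$$\sum_{A\ni0,z}F(A)^2\le C_z\,n\|F\|_1^2.\tag{4.5}$$
In particular $w_k\in\mathcal H_{-1}$. If $G$ has degree $n-1\ge2$, then (2.1) and the antisymmetry of $a$ give
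$$\langle F,\mathcal A_+G\rangle=\sqrt\chi\sum_{[A]}F(A)\sum_{x,y\in A}a(y-x)\big(G(A\setminus y)-G(A\setminus x)\big).$$
By (4.5) and the Cauchy–Schwarz inequality,
$$|\langle F,\mathcal A_+G\rangle|\le C\sqrt n\,\|F\|_1\|G\|_1.\tag{4.6}$$

Next let $F$ and $G$ both have degree $n$. Regard them as functions on $(\mathbb Z^d)^n/\mathbb Z^d$ that vanish when two coordinates coincide. By (4.5), their nearest neighbor energies on this lattice are at most $C_n\|F\|_1^2$ and $C_n\|G\|_1^2$. In this picture $\mathcal A_0$ is a convolution operator, whose symbol is a constant multiple of
$$\sum_{j=1}^n\sum_za(z)\sin(\xi_j\cdot z),\qquad\xi_j\in[-\pi,\pi]^d,\quad\sum_j\xi_j\equiv0\pmod{2\pi}.$$
Near the origin $\sum_j\xi_j=0$, so the linear term vanishes. The symbol is therefore bounded by $C_n\sum_j|\xi_j|^2$, and Plancherel's formula gives $|\langle F,\mathcal A_0G\rangle|\le C_n\|F\|_1\|G\|_1$.

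Suppose now that $F=\sum_nF_n\in\mathcal H_1$ satisfies $\langle F,\mathcal Lg\rangle=0$ for all finitely supported $g$. By the bounds just proved we may take $g=\sum_{n\le M}F_n$. Since $\mathcal A$ is antisymmetric,
$$\sum_{n\le M}\|F_n\|_1^2=\langle F_{M+1},\mathcal A_+F_M\rangle\le C\sqrt M\,\|F_M\|_1\|F_{M+1}\|_1.$$
The right-hand side tends to 0 along a subsequence, because $\sum\|F_n\|_1^2<\infty$. So $F=0$, which means that the functions $\mathcal Lg$ are dense in $\mathcal H_{-1}$. The other claims follow from $\|g\|_1^2=\langle g,-\mathcal Lg\rangle$, which implies $\|g\|_1\le\|\mathcal Lg\|_{-1}$. □

We define the symmetric matrix $D$ by the Green–Kubo formula
$$\gamma_k=4\pi^2\,k\cdot Dk=\sigma_k+\|g_k\|_1^2.\tag{4.7}$$
It is positive definite, since $\gamma_k\ge\sigma_k\geq c|k|^2$. The next lemma shows that $\|\cdot\|_{-1}$ is the right measure of error, even for densities that are far from 1.

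LEMMA 4.3 (The response lemma). *Let $r$ be nonlinear and balanced. Uniformly over admissible $(f,h)$ with $h\le N/\log N$,*
$$L|\pi[fY_k(r)]|\le(C\|r\|_{-1}+o(1))\sqrt h,$$
*where $C$ does not depend on $r$.*

PROOF. Take any sequence of such pairs, and put $\Lambda_L(g)=L\pi[fY_k(g)]/\sqrt h$. Let $b$ be a nearest neighbor edge and $g$ a real local function. Move $\nabla_b$ onto $f$ and use the Cauchy–Schwarz inequality:
$$|\Lambda_L(\nabla_bg)|^2\le\frac CN\sum_x\pi\big[f\,\tau_x\big(g(\eta)^2+g(\eta^b)^2\big)\big]=2C\mu[g^2]+o(1).\tag{4.8}$$
The last step follows from (2.5), as $\operatorname{Ent}f=o(N)$.

Fix a set $A_n$ of each size $n\geq2$. If $|A|=n$, then $\omega_A-\omega_{A_n}$ is a finite sum of terms $\nabla_bg$. Along a subsequence, therefore,
$$F(A)=\lim\Lambda_L(\omega_A-\omega_{A_{|A|}})$$
exists for all $A$. By (4.4), $\Lambda_L(\omega_{A+z}-\omega_A)\to0$, so $F$ is translation invariant. By (4.8),
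$$\Big|\sum_A\hat g(A)(F(A^b)-F(A))\Big|^2\le C\sum_A\hat g(A)^2$$
for all nonlinear $g$. Thus $\sum_A|F(A^b)-F(A)|^2\le C$, that is, $\|F\|_1\le C$.

We claim that in each degree $n$, $F(A)$ has a limit $c_n$ as the diameter of $A$ tends to infinity. Given $(x_1,\dots,x_n)\in(\mathbb Z^d)^n$, form a set by placing a point, for $j=1,\dots,n$ in turn, at the first free site among $x_j,x_j+e_1,\dots$. Neighboring tuples give sets that are joined by boundedly many exchanges, and each exchange is used boundedly often. So $F$ extends to a function of finite energy on $(\mathbb Z^d)^n/\mathbb Z^d\cong\mathbb Z^{d(n-1)}$. Since $d(n-1)\ge3$, the Sobolev inequality shows that such a function differs from a constant by a function in some $\ell^q$, $q<\infty$. This proves the claim.

As $r$ is balanced, $\lim\Lambda_L(r)=\langle F',r\rangle$, where $F'=F-c_n$ in the degrees that occur in $r$ and $F'=0$ in the others. Move the real and imaginary parts of $F'$ towards 0 by $\varepsilon$, stopping at 0. This gives finitely supported functions of no larger energy, which converge pointwise to $F'$ as $\varepsilon\to0$. Hence $|\langle F',r\rangle|\le C\|r\|_{-1}$. □

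LEMMA 4.4 (The eigenvector lemma). *There is $C_k$ with the following property. For every $\varepsilon>0$ there is $c>0$ such that, for $\ell\le h\le N/\log N$, $0\le t\le1$ and every initial density $f_0$, the probability that $f_0(X_0)\le e^h$ and*
$$\big|Y_k(X_t)-e^{(i\nu_k-\gamma_k)t}Y_k(X_0)\big|>\big(\varepsilon+C_k|k\cdot v|\kappa(h)\big)\sqrt h$$
*is at most $e^{-c\ell}$.*

PROOF. Put $\zeta=i\nu_k-\gamma_k$. Take $g$ from Lemma 4.2 and let
$$\Phi=Y_k-iL^{-1}Y_k(g),\qquad V=L^2\mathcal L\Phi-\zeta\Phi.$$
Let $r$ be the nonlinear part of $w_k+\mathcal Lg$. The remaining part comes from the terms of $g$ of degree two, through $\mathcal A_-(\omega_x\omega_y)=2\sqrt\chi\,a(y-x)(\omega_y-\omega_x)$. Its contribution to $L^2\mathcal L\Phi$ is $-(\langle w_k,g\rangle+o(1))Y_k$. So (2.2) gives
$$V=\big(\gamma_k-\sigma_k-\langle w_k,g\rangle+o(1)\big)Y_k-iLY_k(r)+\sum_zO(1)Y_k(\omega_0\omega_z)+O(1)Y_k(g).$$

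Let $(f,h)$ be admissible, and take means under $f\pi$. The last two terms are $o(\sqrt h)$ by (4.4). We have $|\pi[fY_k]|\le C\sqrt h$ by (2.5), and the coefficient of $Y_k$ can be made arbitrarily small by the choice of $g$.

It remains to treat $r$. The function $\mathcal Lg$ is balanced, because it has mean zero under the product measure of every density. The coefficients of $w_k$ sum to $c_k=2\pi\sqrt\chi\,k\cdot v$. Therefore $r-c_k\omega_{-e_1}\omega^R$ is balanced for each $R$. Pairing the flow of Lemma 4.1 with a finitely supported function, and letting $R'\to\infty$, gives $\|\omega_{-e_1}\omega^R\|_{-1}\le CR^{1-d/2}$. By Lemma 4.3 and (4.2),
$$L|\pi[fY_k(r)]|\le\big(C\|r\|_{-1}+CR^{1-d/2}+o(1)+C|k\cdot v|\kappa(h)\big)\sqrt h,$$
where $C$ does not depend on $g$ or $R$. We may thus fix $g$ and $R$ so that
$$|\pi[fV]|\le b\sqrt h,\qquad b=\varepsilon/12+C|k\cdot v|\kappa(h).$$
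If instead $I(f)>h$, apply this to $1+(f-1)h/I(f)$, using the convexity of $I$ and $\pi[V]=0$. For all densities we obtain
$$|\pi[fV]|\le b\sqrt h\,(1+I(f)/h).\tag{4.9}$$

By Dynkin's formula,
$$\Phi(X_t)-e^{\zeta t}\Phi(X_0)=Z+M,\qquad Z=\int_0^te^{\zeta(t-u)}V(X_u)du,$$
where $M$ is the martingale term. We have $\mathbb P_\pi(\operatorname{Re}Z>3b\sqrt h)<e^{-2h}$. Otherwise, by (2.7) and (4.9), the conditional mean of $\operatorname{Re}Z$ given this event would be at most $3b\sqrt h$. The same holds for $-Z$ and $\pm iZ$. Hence $|Z|>6b\sqrt h$ and $f_0(X_0)\le e^h$ occur together with probability at most $4e^{-h}$.

The jumps of $\Phi$ are $O(L^{-1}N^{-1/2})$, so (2.8) gives $P(|M|>\varepsilon\sqrt h/4)\le4e^{-ch}$. Finally, (2.4) gives $\pi(|\Phi-Y_k|>\varepsilon\sqrt h/8)\le e^{-2h}$, which we apply at times 0 and $t$. □

**5. High waves break.** When $\kappa(h)$ is large and $k\cdot v\neq0$, the eigenvector lemma says nothing. We now show that such a wave cannot persist. The reason is that the inviscid Burgers equation has no stationary random solution of finite energy that contains the wave.

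For a function $u$ on $\mathbb R^d/\mathbb Z^d$, write $u_k=\int u(y)e^{2\pi ik\cdot y}dy$. A *test function* is a smooth function $G(u)$ of finitely many $u_k$ which is bounded together with its derivatives. We write $G'(u)[\cdot]$ for its differential.

LEMMA 5.1. *Let $u$ be a real random function with $\|u\|_2\le C$ and $E\|\nabla u\|_2^2<\infty$. Suppose that*
$$E\,G'(u)[v\cdot\nabla(u^2)]=0\tag{5.1}$$
*for all test functions $G$. If $k\cdot v\ne0$, then $u_k=0$ almost surely.*

PROOF. Put $c(\xi)=\int1_{\{u(y)>\xi\}}e^{2\pi ik\cdot y}dy$. For real $\phi\in C_c^\infty(\mathbb R)$ with primitive $B$, let
$$c_\phi(u)=\int\phi(\xi)c(\xi)\,d\xi=\int B(u(y))e^{2\pi ik\cdot y}dy.$$
Apply (5.1) to $c_\phi(u^{(n)})\overline{c_\psi(u^{(n)})}$, where $u^{(n)}$ is the $n$th Fejér mean. The function $v\cdot\nabla(u^2)=2u\,v\cdot\nabla u$ has $L^1$ norm at most $C\|\nabla u\|_2$. So the derivative of $c_\phi(u^{(n)})$ in this direction is dominated, and as $n\to\infty$ it tends to
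$$\int2u\,\phi(u)\,(v\cdot\nabla u)\,e^{2\pi ik\cdot y}dy=-4\pi i(k\cdot v)\,c_{\xi\phi}(u).$$
Here $\xi\phi$ denotes the function $\xi\mapsto\xi\phi(\xi)$. Since $k\cdot v\ne0$, we obtain
$$\iint(\xi-\xi')\,\phi(\xi)\psi(\xi')\,E\big[c(\xi)\overline{c(\xi')}\big]\,d\xi\,d\xi'=0$$
for all $\phi$ and $\psi$. The bounded function $E[c(\xi)\overline{c(\xi')}]$ therefore vanishes almost everywhere, and so $E|c_\phi(u)|^2=0$. Letting $\phi$ increase to 1 gives $u_k=0$. □

LEMMA 5.2 (The breaking lemma). *Let $k\cdot v\ne0$ and $\varepsilon>0$. There is $K$ such that, whenever $h\le N$ and $\kappa(h)\ge K$,*
$$\mathbb P_\pi\Big(\int_0^1|Y_k(X_t)|^2dt>\varepsilon h\Big)\le e^{-2h}.$$

PROOF. Suppose that this fails along a sequence with $L\to\infty$ and $\kappa=\kappa(h)\to\infty$. Let $\mathbb Q$ be $\mathbb P_\pi$ conditioned on the event in question, and let $f_t$ be as in (2.7). For $j\in\mathbb Z^d\setminus\{0\}$ put
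$$u_j(t)=e^{-i\nu_jt}Y_j(X_t)/\sqrt h.$$
By (2.4), there is $C$ such that $\mathbb Q(U_n(X_t)>Ch)\le e^{-h}$ for each fixed $n$. Since $U_n\le CN$, this event is negligible in all moments.

Choose $t$ uniformly in $[0,1]$. Along a subsequence the $u_j(t)$ converge jointly, in law and with all moments, to the Fourier coefficients of a real random function $u$ with $u_0=0$. It satisfies $\|u\|_2\le C$ and $E|u_k|^2\ge\varepsilon$. We obtain a contradiction by checking the other two hypotheses of Lemma 5.1.

*Finite energy.* Put $U_n'=\sum_{|j|\le n}|j|^2|Y_j|^2$. The $Y_j$ are eigenvectors of $L^2\mathcal S$ with eigenvalues $-\sigma_j+o(1)$. Hence
$$-L^2\mathcal SU_n\ge cU_n'-C_n.$$
If $\tilde\omega$ is the projection of $\omega$ on the frequencies $0<|j|\le n$, then for $x,y$ at bounded distance
$$|\nabla_{xy}U_n|\le C|\tilde\omega_x-\tilde\omega_y|+C_nL^{-2}N^{-1}=o(1).$$
By Parseval's formula,
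$$L^2\sum_{x,y}s(y-x)(\nabla_{xy}U_n)^2\le CU_n'+o(1).$$
Take $\phi=e^{c'U_n}$ in (2.6), with $c'$ small and independent of $n$, and use $e^x-1\le x+x^2$ for $|x|\le1$. This gives $\pi[fU'_n]\le CI(f)+C_n$. Now (2.7) shows that $E\sum_{|j|\le n}|j|^2|u_j|^2\le C$ for all $n$.

*The equation.* Let $G$ be a test function. The jumps of $G(u(t))$ are $O(L^{-1}(Nh)^{-1/2})$. By (2.8), its Dynkin martingale satisfies $\mathbb E_\pi e^{\pm hM_1}\le e^{Ch}$, and Jensen's inequality gives $\mathbb E_{\mathbb Q}M_1=O(1)$. As $G$ is bounded,
$$\int_0^1\pi[f_t(\partial_t+L^2\mathcal L)G]\,dt=O(1).$$
Expand $G$ to first order, which costs $O(1/h)$, and insert (2.2). The term $i\nu_jY_j$ cancels against $\partial_t$. By (2.5), all other terms except the one with $w_j$ contribute $O(1)$. Dividing by $\kappa=L\sqrt{h/N}$, we find
$$\mathbb E_{\mathbb Q}\int_0^1G'(u(t))\Big[\Big(-ie^{-i\nu_jt}\frac{\sqrt N}hY_j(w_j)\Big)_j\Big]dt\longrightarrow0.\tag{5.2}$$

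We must identify the limit of the terms $h^{-1}\sqrt N\,Y_j(\omega_0\omega_z)$, multiplied by a first derivative of $G$. Replacing $z$ by $-z$ is a translation and costs $O(1/\kappa)$. So we may assume that $z\notin\{0,1,\dots\}^d$.

A first derivative of $G$ is a bounded linear combination of Lipschitz functions $\Psi$ of finitely many $u_j(t)$ with $1\le\Psi\le C$. The density $f'=f_t\Psi/\pi[f_t\Psi]$ satisfies $I(f')\le CI(f_t)+C/h$. Apply (4.1) to $f'$, with $A=\{z\}$, $R=1$, $R'=\lfloor L/n\rfloor$ and $C(h+I(f_t))$ in place of $h$. After integration over $t$, (2.7) shows that replacing $\omega_z\omega_0$ by $\omega_z\omega^{R'}$ costs $O(1/\kappa+1/n)$.

Now use (4.3). For $|k'|>n^2$ we have $|\alpha_{R'}(k')|\le C/n$, and $\sum|\alpha_{R'}|\le C_n\ell$. By (2.5), these frequencies contribute $O(1/n)+o(1)$. Since $\nu_j$ is linear in $j$, the other frequencies, multiplied by $e^{-i\nu_jt}/h$, converge to
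$$\sum_{|k'|\le n^2}\alpha^{(n)}(k')\,u_{k'}u_{j-k'}.$$
Here $\alpha^{(n)}$ is the Fourier transform of the uniform law on $[0,1/n]^d$. As $n\to\infty$, this sum tends boundedly to $(u^2)_j$.

The coefficients of $w_j$ sum to $2\pi\sqrt\chi\,j\cdot v$. So in the limit the direction in (5.2) becomes
$$-2\pi i\sqrt\chi\,(j\cdot v)(u^2)_j=\sqrt\chi\,(v\cdot\nabla(u^2))_j,$$
and (5.1) holds. □

**6. The mixing time.** Let the initial law be arbitrary, and let $f_j$ be the density of $X_j$ at integer times $j$. We follow the waves together with the likelihood of the state actually visited. Put
$$H_j=\max\{\ell,\lceil\log f_j(X_j)\rceil\},\qquad y_j=\sqrt{H_j},\qquad\kappa_j=\kappa(H_j).$$
For a set $\mathcal K$ of frequencies, let $\mathcal K^\perp=\{k\in\mathcal K:k\cdot v=0\}$. A maximum over the empty set is 0.

LEMMA 6.1 (The two-sided lemma). *Let $\theta>0$, and let $\mathcal K=\{0<|k|\le n\}$ with $n$ sufficiently large. There are $K$, $\beta<1$ and $\varepsilon_L\to0$ such that, with probability $1-o(1)$ uniformly in the initial law, the following hold for all $j\le\log^2N$ and $k\in\mathcal K$.*

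(a) *$H_{j+1}\le\max\{\beta H_j,\ell\}$ and $|Y_k(X_j)|\le Ky_j$.*

(b) *If $H_j\le N/\log N$, then*
$$\Big||Y_k(X_{j+1})|-e^{-\gamma_k}|Y_k(X_j)|\Big|\le\big(\varepsilon_L+K\kappa_j1_{\{k\cdot v\ne0\}}\big)y_j.$$

(c) *If $H_j\le N/\log N$, then*
$$y_{j+1}\le\max\Big\{\sqrt\ell,\ \theta y_j+K\max_{k\in\mathcal M}|Y_k(X_j)|\Big\},$$
*with $\mathcal M=\mathcal K$ when $\kappa_j\le1/K$, and with $\mathcal M=\mathcal K^\perp$ when $\kappa_j\ge K$.*

PROOF. On $\{H_j=h\}$ we have $f_j(X_j)\le e^h$. We use the earlier lemmas from time $j$ and take a union bound over $j$ and the integers $h\le N$. In Lemma 3.2 we also sum over the integers $M\le CN$, and we take $y$ to be a large multiple of $\log N$, which is $o(H_j)$.

Lemma 3.2 with $\delta=C_0$ and $K=0$ gives the first part of (a), and (2.4) gives the second. Lemma 4.4 gives (b) for each fixed $\varepsilon$, and hence for some sequence $\varepsilon_L\to0$.

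For (c), choose $\delta$ so small that the constant $\beta$ of Lemma 3.2 is below $\theta^2/4$. Lemmas 3.1 and 3.2 then give
$$H_{j+1}\le\max\Big\{\ell,\ \frac{\theta^2}2H_j+C\sum_{k\in\mathcal K}\int_j^{j+1}|Y_k(X_t)|^2dt\Big\}.$$
By Fubini's theorem, the set of times in $[j,j+1]$ at which the estimate of Lemma 4.4 fails has measure at most $N^{-2}$, except with probability $N^2e^{-c\ell}$. Since $|Y_k|^2\le CN$, each integral is at most
$$2|Y_k(X_j)|^2+2\big(\varepsilon+C_k|k\cdot v|\kappa_j\big)^2H_j+1.$$
This proves (c) for small $\kappa_j$. For large $\kappa_j$, use this bound when $k\cdot v=0$ and Lemma 5.2 otherwise. □

We derive both bounds by arguing on the event of Lemma 6.1. Note that $H_j$ is nonincreasing on this event.

*The upper bound.* Fix a finite $\gamma$ with $\gamma_*\le\gamma\le\gamma_\perp$, and take $\theta=e^{-\gamma}/2$. Consider a run of steps during which (c) holds with the same set $\mathcal M$, and the error in (b) is $o(y_j)$ for $k\in\mathcal M$. Let $\lambda\ge2\theta$ satisfy $e^{-\gamma_k}\le\lambda<1$ on $\mathcal M$, and put
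$$z_j=\max\Big\{\max_{k\in\mathcal M}|Y_k(X_j)|,\ \frac{\lambda y_j}{2K}\Big\}.$$
By (a), $z_j$ is comparable to $y_j$. By (b) and (c),
$$z_{j+1}\le\max\{(\lambda+o(1))z_j,\ C\sqrt\ell\}.$$
From any starting state, $H_j$ therefore passes through four stages.

1. By (a), it falls below $N/\log N$ in $O(\log\log L)$ steps.
2. Taking $\mathcal M=\mathcal K^\perp$ and $\lambda=e^{-\gamma}$, it falls below $K^2L^{d-2}$ in at most $(1/\gamma+o(1))\log L$ further steps.
3. By (a), it falls below $L^{d-2}/\log L$ in $O(\log\log L)$ further steps.
4. Taking $\mathcal M=\mathcal K$ and $\lambda=e^{-\gamma_*}$, it falls below $C\ell$ in at most $(\frac{d-2}{2\gamma_*}+o(1))\log L$ further steps.

At a deterministic time bounding the sum of these durations, the law of the chain is within $o(1)$ in total variation of a law with density at most $2e^{C\ell}$. The latter has entropy $O(\ell)$. After an additional time $O(\log\log L)$ its entropy is $o(1)$, and Pinsker's inequality shows that the chain is mixed. Letting $\gamma\to\gamma_\perp$ gives the upper bound in (1.1).

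*The lower bound.* We first note that, for fixed $k\ne0$ and $\ell\le h\le N/\log N$,
$$\pi(|Y_k|\ge\sqrt h)\ge e^{-Ch}.\tag{6.1}$$
To see this, let $\mu'$ be the product measure with density $\rho+4\sqrt{\chi h/N}\cos(2\pi k\cdot x/L)$ at $x$, so that $\mu'[Y_k]=2\sqrt h$. By Hoeffding's inequality, we have $|Y_k|\ge\sqrt h$ and $d\mu'/d\mu\le e^{Ch}$ except with $\mu'$-probability $Ce^{-ch}$. By the local limit theorem, there are exactly $\lfloor\rho N\rfloor$ particles with $\mu'$-probability at least $c/\sqrt N$. These two facts give (6.1).

We treat two cases together. In the first, $\gamma=\gamma_*$ and $h_0=L^{d-2}/\log L$. In the second, $\gamma=\gamma_\perp<\infty$ and $h_0=N/\log^2N$. Let $k_0$ attain the minimum defining $\gamma$, and start from $\pi$ conditioned on $|Y_{k_0}|\ge\sqrt{h_0}$. Then $H_0\le Ch_0$ by (6.1).

Put $\lambda=e^{-\gamma}$, and let $\lambda'$ be the largest of the numbers $e^{-\gamma_k}$ below $\lambda$. Apply Lemma 6.1 with $\theta=\lambda'/2$ and $k_0\in\mathcal K$. For $\mathcal M=\mathcal K$ or $\mathcal K^\perp$, define
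$$x_j=\max_{k\in\mathcal M,\ \gamma_k\le\gamma}|Y_k(X_j)|,\qquad z_j=\max\Big\{\frac{y_j}{B^2},\ \max_{k\in\mathcal M,\ \gamma_k>\gamma}\frac{|Y_k(X_j)|}B\Big\}.$$
Choose $B\ge1$ so large that $z_0\le x_0$ and $\theta+K(1+B)/B^2\le\lambda'$. Let $0<\varepsilon<(\lambda-\lambda')/3$. Whenever (c) holds for $\mathcal M$ and the error in (b) is at most $\varepsilon y_j/B^2$ on $\mathcal M$, we have
$$x_{j+1}\ge\lambda x_j-\varepsilon z_j,\qquad z_{j+1}\le\max\big\{(\lambda'+\varepsilon)\max(x_j,z_j),\ \sqrt\ell\big\}.\tag{6.2}$$
In particular,
$$z_j\le x_j\ \text{ and }\ x_j\ge\ell\quad\Longrightarrow\quad z_{j+1}\le x_{j+1}\ \text{ and }\ x_{j+1}\ge(\lambda-\varepsilon)x_j.\tag{6.3}$$
In the first case $\kappa_j=o(1)$ throughout, so (6.3) applies at every step with $\mathcal M=\mathcal K$.

In the second case, (6.3) applies with $\mathcal M=\mathcal K^\perp$ up to the first time $j_1$ at which $\kappa_{j_1}<K$. At that time some $k_1\in\mathcal K^\perp$ with $\gamma_{k_1}=\gamma$ satisfies
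$$x^*:=|Y_{k_1}(X_{j_1})|\ge y_{j_1}/B^2,\qquad x^*\ge cL^{(d-2)/2}.$$
We must now cross the range where $\kappa_j$ is of order one. Since $k_1\cdot v=0$, (b) shows that for every fixed $T$
$$|Y_{k_1}(X_{j_1+i})|\ge\tfrac12\lambda^ix^*\qquad(0\le i\le T).\tag{6.4}$$

Switch to $\mathcal M=\mathcal K$. By (a), there is a constant $T_0$ such that (6.2) holds from time $j_1+T_0$ onwards, and $z_{j_1+T_0}\le Cx^*$. As long as $z_j>x_j$, each step multiplies $z_j$ by at most $\lambda'+\varepsilon<\lambda$. Choose $T$ with $C(\lambda'+\varepsilon)^{T-T_0}<\frac12\lambda^T$. Then (6.4) forces $z_j\le x_j$ at some time between $j_1+T_0$ and $j_1+T$. From that time on (6.3) applies again.

In both cases we conclude that
$$\max_{k\in\mathcal K}|Y_k(X_j)|\ge c(\lambda-\varepsilon)^j\sqrt{h_0}$$
for as long as the right-hand side is at least $\ell$. Under $\pi$, the left-hand side is below $\ell$ with probability $1-o(1)$, by (2.4). So the distance to $\pi$ is $1-o(1)$ until time
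$$(1-o(1))\frac{\log h_0}{2\log(1/(\lambda-\varepsilon))}.$$
By convexity the same is true from some deterministic starting state. Letting $\varepsilon\to0$ gives the two lower bounds in (1.1). We have proved the following.

THEOREM 6.2. *Let $d\ge3$ and $\rho\in(0,1)$, and let $p$ be finitely supported jump rates whose support generates $\mathbb Z^d$. Define $\gamma_k$ by (4.7). The exclusion process on $\mathbb Z_L^d$ with $\lfloor\rho L^d\rfloor$ particles satisfies (1.1) for every $\alpha\in(0,1)$. In particular:*

(i) *If the coordinates of the drift $v$ are linearly independent over $\mathbb Q$, there is a cutoff at*
$$\frac{d-2}{2\gamma_*}L^2\log L.$$

(ii) *If $k\cdot v=0$ for some $k$ with $\gamma_k=\gamma_*$, for instance if $v=0$, there is a cutoff at*
$$\frac{d}{2\gamma_*}L^2\log L.$$

For any given support, (i) covers Lebesgue almost every choice of rates. This includes almost every totally asymmetric process with jumps $e_1,\dots,e_d$.

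For an explicit comparison, let $p(\pm e_i)=1\pm q_i$ with $|q_i|\le1$, so that $\sigma_k=4\pi^2\sum_ik_i^2$. If some $q_i$ is zero, then $w_{e_i}=0$, and (ii) gives a cutoff at $\frac d{8\pi^2}L^2\log L$, just as for the symmetric process. If the $q_i$ are rationally independent, the cutoff comes no later than $\frac{d-2}{8\pi^2}L^2\log L$. In three dimensions, an arbitrarily small generic bias thus makes the mixing at least three times faster.

The case $\gamma_*<\gamma_\perp<\infty$ is not settled. There the ratio of the two bounds in (1.1) is at most $1+2/d$. We expect the lower bound to be the truth, but our error terms do not exclude a small transfer from the waves orthogonal to $v$ to the slower waves.
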